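\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\DeclareMathOperator{\ran}{ran}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\supp}{supp}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[Schauder Bases for Free Group Algebras]{Schauder Bases for Free Group Algebras and QWEP $C^*$-Algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct an orthonormal sequence in the group algebra of a free group which is a Schauder basis for the reduced $C^*$-algebra, for the Fourier algebra, and for all the noncommutative $L_p$-spaces in between. This solves a problem of Junge, Nielsen, Ruan, and Xu. By storing the redundancy of a Schauder frame in a sum of matrix algebras, we also prove that a separable QWEP $C^*$-algebra, or the separable predual of a QWEP von Neumann algebra, has a Schauder basis if and only if it has the bounded approximation property.
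\end{abstract}

\maketitle

\section{Introduction}

A sequence of pairs $(x_i,f_i)_{i=1}^\infty$, taken from a Banach space $X$ and its dual, is a {\em Schauder frame} when
\[
x=\sum_{i=1}^\infty f_i(x)x_i\hspace{1cm}\textrm{for all }x\in X.
\]
If moreover $f_i(x_j)=\delta_{ij}$, then $(x_i)_{i=1}^\infty$ is a {\em Schauder basis}. By a theorem of Pe{\l}czy{\'n}ski \cite{Pel}, a separable space has a frame exactly when it has the {\em bounded approximation property} (BAP), meaning that its identity is the pointwise limit of a sequence of finite rank operators. Szarek \cite{Sz} proved that such a space may have no basis. In a concrete space a summation method will often produce a frame, and it is then a separate problem to remove the redundancy.

We consider this problem for operator algebras. Let $\Gamma$ be a countable group and let $\C[\Gamma]$ be the span of the left translations $\lambda_g$ on $\ell_2(\Gamma)$. Its norm closure is the reduced $C^*$-algebra $C_r^*(\Gamma)$, and its weak closure is the von Neumann algebra $VN(\Gamma)$. The trace $\tau$ on $VN(\Gamma)$ picks out the coefficient of the identity, and $L_p(VN(\Gamma))$ is the completion of $\C[\Gamma]$ under $\|x\|_p=\tau(|x|^p)^{1/p}$. For $p=2$ this is $\ell_2(\Gamma)$, and for $p=1$ it is isometric to the Fourier algebra of $\Gamma$. A function $\varphi$ on $\Gamma$ defines the multiplier $m_\varphi(\lambda_g)=\varphi(g)\lambda_g$.

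For the free groups $\F_n$, Haagerup \cite{H} proved in 1979 that the identity of $C_r^*(\F_n)$ is a pointwise limit of contractive finite rank multipliers. Liu and Ruan \cite{LR} later wrote down a completely bounded frame for $C_r^*(\F_2)$. Junge, Nielsen, Ruan, and Xu \cite{JNRX} constructed bases, with uniformly completely bounded partial sums, for all separable nuclear $C^*$-algebras and for $L_p(VN(\F_n))$ with $1<p<\infty$; see also \cite{JR}. Their method factors the identity through matrices by completely bounded maps, which nonamenability forbids when $p=1$ or $p=\infty$. They left open whether $C_r^*(\F_n)$ and $L_1(VN(\F_n))$ have a basis at all, and we know of no earlier answer for either space. Our first theorem gives a single basis for the whole scale, which plays the role that Franklin's orthonormal system \cite{Fr} plays on the interval.

\begin{theorem}\label{T:group}
Let $\Gamma$ be a countable group with the following properties.
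\begin{enumerate}
\item[(a)] There are finitely supported functions on $\Gamma$ which converge pointwise to $1$ and whose multipliers are uniformly bounded on $C_r^*(\Gamma)$.
\item[(b)] $\Gamma$ is hyperlinear, that is, $VN(\Gamma)$ has a trace preserving embedding into a tracial ultraproduct of matrix algebras.
\item[(c)] $VN(\Gamma)$ is of type $\mathrm{II}_1$.
\end{enumerate}
Then there is an orthonormal sequence $(x_i)_{i=1}^\infty$ with linear span $\C[\Gamma]$ which is a Schauder basis for $C_r^*(\Gamma)$ and for $L_p(VN(\Gamma))$ for every $1\leqslant p<\infty$. In particular, this holds for $\Gamma=\F_n$ with $2\leqslant n\leqslant\infty$.
\end{theorem}

Weakly amenable groups satisfy (a), residually finite groups satisfy (b), and nonamenable groups satisfy (c). Thus the theorem also covers lattices in the simple matrix Lie groups of real rank one \cite{CH} and all residually finite nonelementary hyperbolic groups \cite{Oz2}.

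Our starting point is the work of Beanland and Freeman \cite{BF} on associated spaces. A frame for $X$ is the image of a basis of a larger space $Z=X\oplus W$ under the projection onto $X$. One calls $Z$ an {\em associated space}, and $W$ records the redundancy of the frame. For a shrinking frame, Beanland and Freeman design the norm of $Z$ so that $W$ is saturated with copies of $c_0$, and the basis of $Z$ is then shrinking as well. Their norm is not available here, since a shrinking frame forces the dual to be separable. What we keep is the idea of prescribing $W$. We make $W$ a $c_0$-sum of matrix algebras, which a $C^*$-algebra can absorb, so that the associated space is isomorphic to $X$ itself.

This works far beyond groups. A $C^*$-algebra is {\em QWEP} if it is a quotient of a $C^*$-algebra with the weak expectation property \cite{K,Oz1}. The class contains all nuclear $C^*$-algebras, as well as $C_r^*(\F_n)$ and $VN(\F_n)$.

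\begin{theorem}\label{T:qwep}
Let $X$ be a separable Banach space which is either
\begin{enumerate}
\item a QWEP $C^*$-algebra, or
\item the predual of a QWEP von Neumann algebra.
\end{enumerate}
Then $X$ has a Schauder basis if and only if it has the BAP.
\end{theorem}

No trace is needed here. For instance, part (2) applies to the free Araki--Woods factors with separable predual, by \cite{PS} and \cite{HR}.

Several of our tools come from earlier work. Pisier \cite{Pi} showed that QWEP algebras can be factored through matrices by maps which are not completely bounded, and deduced that $VN(\F_n)$ is isomorphic to $B(\ell_2)$ as a Banach space. Adding a sum of finite dimensional spaces in order to create a basis goes back to Johnson \cite{J} and Lusky \cite{Lu1,Lu2}. Our induction for Theorem \ref{T:group} follows the pattern used for $\mathcal L_p$-spaces in \cite{JRZ,NW,JNRX}.

Section \ref{S:matrix} contains the facts about matrices that we need. In Section \ref{S:cstar} we construct the associated space and prove part (1) of Theorem \ref{T:qwep}. In Section \ref{S:group} we carry out the absorption one step at a time, while preserving inner products, and prove Theorem \ref{T:group}. The last section treats preduals. There we first prove that the BAP of a von Neumann algebra predual can always be realized by commuting operators.

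\section{Schauder bases and matrix algebras}\label{S:matrix}

All spaces are complex. We write $M_N$ for the $N\times N$ matrices with the operator norm and $S_1^N$ for its dual. A separable space has the BAP if and only if there is a constant $\beta$ such that each finite dimensional subspace is fixed pointwise by a finite rank operator of norm at most $\beta$.

A {\em finite dimensional decomposition} (FDD) is given by finite rank projections $(P_n)$ which converge pointwise to the identity and satisfy $P_nP_m=P_{\min(m,n)}$. Its {\em blocks} are the ranges of $P_n-P_{n-1}$, where $P_0=0$. If the blocks have bases with uniformly bounded basis constants, then listing these bases one after another gives a Schauder basis. Matrix spaces are suitable blocks.

\begin{lemma}\label{L:units}
The matrix units can be ordered so that every partial sum projection has norm at most $2$ on both $M_N$ and $S_1^N$.
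\end{lemma}

\begin{proof}
After the entries of the upper left $k\times k$ corner, list $e_{1,k+1},\dots,e_{k,k+1}$ and then $e_{k+1,1},\dots,e_{k+1,k+1}$. Each initial segment is a disjoint union of at most two rectangles. The projection onto a rectangle has the form $x\mapsto pxq$ for orthogonal projections $p$ and $q$.
\end{proof}

The most obvious orthonormal system in a group algebra cannot be used.

\begin{example}
No ordering of $(\lambda_g)_{g\in\F_n}$ is a basis for $C_r^*(\F_n)$. Indeed, a partial sum projection leaves invariant the copy of $C(\mathbb T)$ generated by one free generator. It acts there as convolution with a sum of $k$ distinct characters, and $k\to\infty$ along the partial sums. The norm of such a convolution is at least $c\log k$ for an absolute constant $c>0$ by \cite{MPS}.
\end{example}

Recall that $B\subseteq B(H)$ has the {\em weak expectation property} if the inclusion of $B$ in $B^{**}$ extends to a completely positive contraction $B(H)\to B^{**}$. We use the principle of local reflexivity in the following form. If $E$ is finite dimensional, $a:E\to Y^{**}$ is linear, $\varepsilon>0$, and $V\subseteq Y^*$ is finite dimensional, then there is $a_0:E\to Y$ with $\|a_0\|\leqslant(1+\varepsilon)\|a\|$ such that $a_0e$ and $ae$ agree on $V$ for all $e\in E$.

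The next proposition is a variant of the factorization in \cite{Pi}, and it has a short direct proof.

\begin{proposition}\label{P:factor}
Let $X$ be a QWEP $C^*$-algebra and let $R$ be a finite rank operator on $X$ with range $F$. Then there are $N$ and operators $a:F\to M_N$ and $v:M_N\to F$ such that
\[
va=R|_F,\qquad \|a\|\leqslant1,\qquad\|v\|\leqslant2\|R\|.
\]
If $X$ is the predual of a QWEP von Neumann algebra, the same holds with $S_1^N$ in place of $M_N$.
\end{proposition}

\begin{proof}
For an operator $w:E\to F$ between finite dimensional spaces, let $\gamma(w)$ be the infimum of $\|v\|\|u\|$ over all factorizations $w=vu$ through some $M_N$. Block diagonal matrices show that $\gamma$ is a norm, so it is continuous on $L(E,F)$. Call a Banach space $Y$ {\em good} if $\gamma(ba)\leqslant\|a\|\|b\|$ for all $a:E\to Y$ and $b:Y\to F$ with $E$ and $F$ finite dimensional.

The compact operators $K(H)$ are good, as one sees by compressing $a$ with finite rank projections. A $1$-complemented subspace of a good space is good. If $Y^{**}$ is good then so is $Y$, because $b$ extends to $Y^{**}$ with the same norm.

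Conversely, suppose that $Y$ is good, and let $a:E\to Y^{**}$ and $b:Y^{**}\to F$. Local reflexivity applied to $b^*:F^*\to Y^{***}$ gives $b_0:Y\to F$ with $b_0^{**}a=ba$ and $\|b_0\|\leqslant(1+\varepsilon)\|b\|$. A second application gives $a_0:E\to Y$ with $b_0a_0=b_0^{**}a$ and $\|a_0\|\leqslant(1+\varepsilon)\|a\|$. Hence $Y^{**}$ is good. In particular, $B(H)=K(H)^{**}$ and $B(H)^{**}$ are good.

Now let $A=B/J$, where $B\subseteq B(H)$ has the weak expectation property. The weak$^*$ continuous extension of the weak expectation is a contractive projection of $B(H)^{**}$ onto $B^{**}$, and $B^{**}=A^{**}\oplus_\infty J^{**}$. Thus $A^{**}$ is good, and so is $A$.

The operator $R|_F:F\to F$ is the inclusion $F\to X$ followed by $R:X\to F$. In the first case this gives $\gamma(R|_F)\leqslant\|R\|$. In the second case $X^*$ is good, so $\gamma((R|_F)^*)\leqslant\|R\|$, and we take adjoints. Rescaling the two factors completes the proof.
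\end{proof}

\section{Constructing an associated basis for a $C^*$-algebra}\label{S:cstar}

We first fix some notation. Let $(G_n)$ be finite dimensional spaces, and let $u_n:X\to G_n$ and $v_n:G_n\to X$ be operators of norm at most $C$, where $C\geqslant1$. Put $T_n=v_nu_n$. We assume that
\begin{equation}\label{E:system}
T_nx\to x\ \textrm{ for all }x\in X,\qquad\textrm{and}\qquad T_mv_n=v_n\ \textrm{ for all }m>n.
\end{equation}
The following construction is essentially that of Lusky \cite{Lu1}. We give the proof because we need to know both the blocks and the complement of $X$ exactly.

\begin{proposition}\label{P:c0}
If \eqref{E:system} holds, then $Z=X\oplus(\sum G_n)_{c_0}$ has an FDD whose $n$th block is $C^2$-isomorphic to $G_n$ in an equivalent norm on $Z$.
\end{proposition}

\begin{proof}
For $z=(x,(g_n))\in Z$ put $\gamma_nz=u_nx+g_n$ and $|z|=\sup_n\|\gamma_nz\|$. As $x=\lim v_n\gamma_nz$, we have $\|x\|\leqslant C|z|$ and $\|g_n\|\leqslant(1+C^2)|z|$. Thus $|\cdot|$ is an equivalent norm.

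Let $P_nz$ be the element of $Z$ whose component in $X$ is $x'=v_n\gamma_nz$ and which satisfies
\[
\gamma_kP_nz=\gamma_kz\ \textrm{ for }k\leqslant n,\qquad \gamma_kP_nz=u_kx'\ \textrm{ for }k>n.
\]
Its component in $G_k$ vanishes for $k>n$, so it does belong to $Z$. The operator $P_n$ has finite rank, and $|P_nz|\leqslant C^2|z|$.

Since $P_nz$ depends only on $\gamma_1z,\dots,\gamma_nz$, we have $P_nP_m=P_n$ for $m\geqslant n$. If $m>n$, then $v_m\gamma_mP_nz=T_mx'=x'$ by \eqref{E:system}, and hence $P_mP_n=P_n$. Furthermore,
\[
|P_nz-z|=\sup_{k>n}\|u_k(v_n\gamma_nz-x)-g_k\|\longrightarrow0.
\]
So $(P_n)$ defines an FDD. Its $n$th block consists of those $z\in\ran P_n$ with $\gamma_kz=0$ for all $k<n$. The map $\gamma_n$ takes this block onto $G_n$, and on the block $\|\gamma_nz\|\leqslant|z|\leqslant C^2\|\gamma_nz\|$.
\end{proof}

We next locate the complement inside the algebra. For a $C^*$-algebra $D$, let $r(D)$ be the supremum of the dimensions of its irreducible representations.

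\begin{proposition}\label{P:absorb}
Let $A$ be a separable $C^*$-algebra with $r(A)=\infty$. Then $A$ is isomorphic to $A\oplus(\sum M_{N_i})_{c_0}$ for every sequence $(N_i)$.
\end{proposition}

\begin{proof}
We claim that if $r(D)=\infty$ and $k\geqslant1$, then $D$ has $C^*$-subalgebras $D'$ and $D''$ with $D'D''=0$, $r(D')\geqslant k$, and $r(D'')=\infty$. We use the following fact. If $b$ is a positive element of the unitization of $D$ and $\pi$ is irreducible, then $\overline{bDb}$ acts irreducibly on the closure of the range of $\pi(b)$.

By Kadison's transitivity theorem, there are an irreducible $\pi$ and a selfadjoint $h\in D$ such that both $1$ and $-1$ are eigenvalues of $\pi(h)$ of multiplicity at least $k$. Let $f(t)=\min(1,(\frac12-t)_+)$. Then $f(h)+f(-h)=1$. After replacing $h$ by $-h$ if necessary, the ranks of $\sigma(f(h))$ therefore have no finite bound as $\sigma$ runs over the irreducible representations of $D$. With $b=(h-\frac12)_+$, the algebras $D'=\overline{bDb}$ and $D''=\overline{f(h)Df(h)}$ prove the claim.

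Iterating the claim gives mutually orthogonal subalgebras $D_k$ of $A$ with $r(D_k)\geqslant k$. Let $N\leqslant k$. Take an irreducible representation of $D_k$ on a space $H_k$ of dimension at least $N$, and extend it to a representation $\pi$ of $A$ on a larger Hilbert space. For an isometry $V:\ell_2^N\to H_k$, put $\psi_k(a)=V^*\pi(a)V$. This is a contraction $A\to M_N$, and it vanishes on $D_l$ for $l\neq k$. As $B(H_k)$ is a direct summand of $D_k^{**}$, the map $x\mapsto VxV^*$ yields a contractive right inverse of $(\psi_k|_{D_k})^{**}$. Local reflexivity then gives $\phi_k:M_N\to D_k$ with $\|\phi_k\|\leqslant2$ and $\psi_k\phi_k=I$.

Let $(n_i)$ list every positive integer infinitely often, and let $W=(\sum M_{n_i})_{c_0}$. Choose disjoint infinite sets of integers $I_i\subseteq[n_i,\infty)$, and use $N=n_i$ above for each $k\in I_i$. Let $(a_l)$ be dense in $A$. By compactness, there are distinct $k(i),k'(i)\in I_i$ with
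\[
\|\psi_{k(i)}(a_l)-\psi_{k'(i)}(a_l)\|\leqslant1/i\hspace{1cm}\textrm{for all }l\leqslant i.
\]
Thus $\Psi=(\psi_{k(i)}-\psi_{k'(i)})_i$ maps $A$ boundedly into $W$. By orthogonality, $\Phi((g_i))=\sum\phi_{k(i)}(g_i)$ maps $W$ into $A$ with norm at most $2$, and $\Psi\Phi=I$. So $W$ is isomorphic to a complemented subspace of $A$. Finally, $W\oplus_\infty(\sum M_{N_i})_{c_0}$ is isometric to $W$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:qwep}(1)]
Every space with a basis has the BAP. Conversely, let $A$ be a separable QWEP $C^*$-algebra with the BAP. If $r(A)<\infty$, then $A$ is nuclear and has a basis by \cite{JNRX}. So assume that $r(A)=\infty$.

Choose finite rank operators $R_n$ of norm at most $\beta$ such that $R_n$ fixes the first $n$ terms of a dense sequence and the ranges of $R_1,\dots,R_{n-1}$. Proposition \ref{P:factor} gives $a_n:\ran R_n\to M_{N_n}$ and $v_n:M_{N_n}\to\ran R_n$ with $v_na_nR_n=R_n^2$. With $u_n=a_nR_n$ we have $T_n=R_n^2$, and \eqref{E:system} holds with $C=2\beta$. By Proposition \ref{P:c0} and Lemma \ref{L:units}, the space $A\oplus(\sum M_{N_n})_{c_0}$ has a basis. By Proposition \ref{P:absorb}, this space is isomorphic to $A$.
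\end{proof}

\section{Constructing an orthonormal basis}\label{S:group}

Throughout this section $\Gamma$ satisfies the hypotheses of Theorem \ref{T:group}. For $F\subseteq\Gamma$ we write $\C[F]$ for the span of $\{\lambda_g:g\in F\}$. A {\em tracial algebra} will mean a finite dimensional $C^*$-algebra with a faithful tracial state, and $M_N$ carries its normalized trace $\tr$. These algebras and $VN(\Gamma)$ have norms $\|\cdot\|_1$ and $\|\cdot\|_\infty$ and an inner product, all determined by the trace.

For a linear map $T$ between subspaces of such algebras, put
\[
\tn{T}=\max\big(\|T\|_{1\to1},\|T\|_{\infty\to\infty}\big).
\]
On a tracial algebra each of the two norms is dual to the other under the inner product. The same is true on $\C[\Gamma]$, by Kaplansky's density theorem. Hence, if $T$ acts between two of these spaces and has an adjoint $T^\dagger$ for the inner products, then $\tn{T^\dagger}=\tn{T}$.

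\begin{definition}
A {\em $K$-embedding} of a tracial algebra $G$ is a linear map $\iota:G\to\C[\Gamma]$ which preserves inner products and satisfies $\tn{\iota}\leqslant K$.
\end{definition}

The orthogonal projection onto the range of a $K$-embedding is $\iota\iota^\dagger$, so its norm $\tn{\cdot}$ is at most $K^2$. Our aim is to split $\C[\Gamma]$ into orthogonal blocks which are ranges of $K$-embeddings of matrix algebras, for one value of $K$.

\begin{remark}\label{R:gram}
Suppose that linear maps $w_k$ on a fixed finite dimensional space $E$ satisfy $\langle w_kx,w_ky\rangle\to\langle x,y\rangle$ along a filter. Then the Gram operators $D_k=w_k^\dagger w_k$ on $E$ tend to the identity. Thus $w_kD_k^{-1/2}$ is eventually defined and preserves inner products, and $\tn{D_k^{-1/2}}\to1$.
\end{remark}

\begin{remark}\label{R:mult}
There is $\Lambda\geqslant1$ such that every finite $F\subseteq\Gamma$ admits a finitely supported real function $\varphi$ with $\varphi|_F=1$ and $\tn{m_\varphi}\leqslant\Lambda$ on $VN(\Gamma)$. Indeed, conjugating coefficients preserves the operator norm, so we may take real parts in (a). The indicator of a point is a multiplier of norm one, so a small correction gives $\varphi|_F=1$. Since $m_\varphi^\dagger=m_\varphi$, the bound on $C_r^*(\Gamma)$ passes by duality to $L_1(VN(\Gamma))$ and then to $VN(\Gamma)$.
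\end{remark}

The first lemma provides the room in which the redundancy will be stored.

\begin{lemma}\label{L:far}
For every tracial algebra $G$ and every finite $F\subseteq\Gamma$, there is a $2\Lambda$-embedding of $G$ whose range is orthogonal to $\C[F]$.
\end{lemma}

\begin{proof}
By (c), $VN(\Gamma)$ contains a unital copy of the hyperfinite $\mathrm{II}_1$ factor. Hence there is a trace preserving $*$-homomorphism $\sigma:G\to VN(\Gamma)$. Let $\varphi_k$ be given by Remark \ref{R:mult} for finite sets increasing to $\Gamma$. Then $\tn{m_{\varphi_k}\sigma}\leqslant\Lambda$, and $m_{\varphi_k}\sigma\to\sigma$ pointwise in $\ell_2(\Gamma)$. Remark \ref{R:gram} now gives a $2\Lambda$-embedding, with range in $\C[F']$ for some finite $F'$. As $\Gamma$ is infinite, there is $g$ with $gF'\cap F=\emptyset$. We multiply the embedding on the left by $\lambda_g$.
\end{proof}

The second lemma replaces Proposition \ref{P:factor}.

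\begin{lemma}\label{L:model}
For every finite dimensional $E\subseteq\C[\Gamma]$, there are $N$ and a linear map $w:E\to M_N$ which preserves inner products and satisfies $\tn{w}\leqslant3$.
\end{lemma}

\begin{proof}
By (b), we may regard $VN(\Gamma)$ as a subalgebra of a tracial ultraproduct of algebras $M_{N_k}$. All limits below are along the ultrafilter. By lifting a basis of $E$, choose uniformly bounded linear maps $w_k^0:E\to M_{N_k}$ such that $(w_k^0x)_k$ represents $x$.

Let $\mathcal N$ be a finite $\frac14$-net in the unit sphere of $(E,\|\cdot\|_\infty)$. For $x\in\mathcal N$, let $q_k(x)$ be the spectral projection of $|w_k^0x|$ for the interval $(\frac32,\infty)$. Then
\[
\tr q_k(x)\leqslant2\tr\big((|w_k^0x|-1)_+\big)\longrightarrow2\tau\big((|x|-1)_+\big)=0.
\]
Put $p_k=1-\bigvee_{x\in\mathcal N}q_k(x)$ and $w_kx=(w_k^0x)p_k$. We have $\|w_kx\|_\infty\leqslant\frac32$ for $x\in\mathcal N$, and hence $\|w_k\|_{\infty\to\infty}\leqslant2$.

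Since $\tr p_k\to1$, the sequence $(w_kx)_k$ still represents $x$. Therefore the inner products converge and $\|w_kx\|_1\to\|x\|_1$. As $E$ is finite dimensional, $\|w_k\|_{1\to1}\to1$. The lemma follows from Remark \ref{R:gram}.
\end{proof}

Composing $w$ with a multiplier gives a factorization through $M_N$, but not a projection. We correct the defect by rotating part of $M_N$ into a distant copy of itself. The sine and cosine serve the same purpose as in the local trigonometric bases of Coifman and Meyer \cite{CM}.

\begin{proposition}\label{P:rotate}
There is a constant $K\geqslant2\Lambda$, depending only on $\Lambda$, such that for every finite $F\subseteq\Gamma$ some matrix algebra has a $K$-embedding whose range contains $\C[F]$.
\end{proposition}

\begin{proof}
Take $\varphi$ from Remark \ref{R:mult}, let $E=\C[\supp\varphi]$, and take $w:E\to M_N$ from Lemma \ref{L:model}. Define $u=wm_\varphi:\C[\Gamma]\to M_N$. Then $u^\dagger=m_\varphi w^\dagger$ maps $M_N$ into $E$, and
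\[
u^\dagger u=m_\varphi^2,\qquad\tn{u^\dagger}=\tn{u}\leqslant3\Lambda.
\]
The operator $t=uu^\dagger$ on $M_N$ is selfadjoint for the inner product, and $\tn{t}\leqslant9\Lambda^2$.

Consider the entire functions
\[
s(z)=\frac{\sin(\frac\pi2\sqrt z)}{\sqrt z}\qquad\textrm{and}\qquad c(z)=\cos(\tfrac\pi2\sqrt z).
\]
Their Taylor coefficients are real, so $s(t)$ and $c(t)$ are selfadjoint. The Taylor series bound $\tn{s(t)}$ and $\tn{c(t)}$ in terms of $\Lambda$ alone.

By Lemma \ref{L:far}, there is a $2\Lambda$-embedding $\iota$ of $M_N$ with range orthogonal to $E$. Put
\[
j=u^\dagger s(t)+\iota\,c(t):M_N\to\C[\Gamma].
\]
Then $\tn{j}$ is bounded in terms of $\Lambda$. The two terms have orthogonal ranges, so
\[
j^\dagger j=s(t)\,t\,s(t)+c(t)^2=I.
\]
If $x\in\C[F]$, then $u^\dagger ux=x$ and hence $t(ux)=ux$. As $s(1)=1$ and $c(1)=0$, we obtain $j(ux)=u^\dagger ux=x$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:group}]
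Enumerate $\Gamma$ as $(g_n)$, and let $K$ be as in Proposition \ref{P:rotate}. We construct tracial algebras $G_n$ and $2K$-embeddings $\iota_n$ of $G_n$, with ranges $Y_n$, such that for all $n$
\begin{itemize}
\item[(i)] $Y_n\subseteq Y_{n+1}$ and $\lambda_{g_n}\in Y_{n+1}$,
\item[(ii)] $Y_{n+1}\ominus Y_n$ is the range of a $7K^3$-embedding $\kappa_n$ of a matrix algebra $M_{N_n}$.
\end{itemize}
Start with $G_1=\C$ and $Y_1=\C1$.

Suppose that $\iota_n$ is given. Proposition \ref{P:rotate} provides a $K$-embedding $j$ of some $M_{N_n}$ whose range contains $Y_n$ and $\lambda_{g_n}$. Lemma \ref{L:far} provides a $K$-embedding $\iota'$ of $G_n$ whose range is orthogonal to that of $j$. Let $G_{n+1}=M_{N_n}\oplus G_n$, where each summand has weight $\frac12$ in the trace, and put
\[
\iota_{n+1}(a,b)=\tfrac1{\sqrt2}(ja+\iota'b).
\]
This map preserves inner products. Since $\|(a,b)\|_\infty=\max(\|a\|_\infty,\|b\|_\infty)$ and $\|(a,b)\|_1=\frac12(\|a\|_1+\|b\|_1)$, we have $\tn{\iota_{n+1}}\leqslant\sqrt2K$. Note that this bound does not involve $\tn{\iota_n}$. Property (i) is clear.

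For (ii), observe that $Y_{n+1}\ominus Y_n=(\ran j\ominus Y_n)\oplus\ran\iota'$, and define
\[
\kappa_n=(I-\iota_n\iota_n^\dagger)j+\iota'\iota_n^\dagger j.
\]
If $ja=y+\iota_nb$ with $y\perp Y_n$, then $\kappa_na=y+\iota'b$. Hence $\kappa_n$ preserves inner products and maps $M_{N_n}$ onto $Y_{n+1}\ominus Y_n$. Also $\tn{\kappa_n}\leqslant K(1+4K^2+2K^2)\leqslant7K^3$. This completes the construction.

Let $(x_i)$ consist of $1$, followed for $n=1,2,\dots$ by the vectors $\kappa_n(\sqrt{N_n}\,e_{ab})$ in the order of Lemma \ref{L:units}. This sequence is orthonormal, and its span is $\C[\Gamma]$ by (i). Each of its partial sum projections has the form
\[
S=\iota_n\iota_n^\dagger+\kappa_nQ\kappa_n^\dagger,
\]
where $Q$ is zero or a partial sum projection for the matrix units. Thus $\tn{S}\leqslant4K^2+98K^6$. By density and duality, the same bound holds on $C_r^*(\Gamma)$, $L_1(VN(\Gamma))$, and $VN(\Gamma)$. By interpolation it holds on every $L_p(VN(\Gamma))$. As $\C[\Gamma]$ is dense in $C_r^*(\Gamma)$ and in $L_p(VN(\Gamma))$ for $p<\infty$, the sequence $(x_i)$ is a Schauder basis for each of these spaces.

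Finally, the free groups satisfy (a) by \cite{H}, and they are residually finite and nonamenable.
\end{proof}

\section{Preduals with the bounded approximation property}\label{S:predual}

For a predual the redundancy has to be stored in an $\ell_1$-sum, and this requires more of the approximating operators. The construction in \cite{BF} rests on an estimate for shrinking frames, which says that an initial partial sum operator almost annihilates the distant ones. The relation $T_iT_j=T_i$ below is an exact form of that estimate. We obtain it for preduals of von Neumann algebras without any shrinking or QWEP hypothesis.

\begin{theorem}\label{T:commute}
Let $M$ be a von Neumann algebra whose predual $M_*$ is separable and has the BAP. Then there are finite rank operators $T_i$ on $M_*$ which converge pointwise to the identity and satisfy $T_iT_j=T_jT_i=T_i$ for all $i<j$.
\end{theorem}

We postpone the proof and first deduce the second part of Theorem \ref{T:qwep}. We return to the notation of Section \ref{S:cstar}. The next proposition adapts the constructions of \cite{J,Lu2}.

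\begin{proposition}\label{P:l1}
Suppose that \eqref{E:system} holds, that $u_nT_m=u_n$ for all $m>n$, and that the spaces $G_n$ have bases with uniformly bounded basis constants. Then $X\oplus W\oplus W$ has a basis, where $W=(\sum G_n)_{\ell_1}$.
\end{proposition}

\begin{proof}
Let $t_n=u_nv_n$. Define $j_n:G_n\to X\oplus W$ and $\rho_n:X\oplus W\to G_n$ by
\[
j_ng=(v_ng,(I-t_n)g),\qquad\rho_n(x,(g_k))=(2I-t_n)u_nx+(I-t_n)g_n,
\]
where $(I-t_n)g$ is placed in the $n$th coordinate of $W$. Then $\rho_nj_n=(2I-t_n)t_n+(I-t_n)^2=I$. Hence the operators $Q_n=j_n\rho_n$ are uniformly bounded projections, and their ranges are uniformly isomorphic to $G_n$. Let $e_k$ be the coordinate projection onto $G_k$, and consider the projections $P_n=Q_n+\sum_{k<n}e_k$.

Let $m>n$. If $T_mx=x$, then $Q_m(x,0)=j_mu_mx=(x,0)$. So $P_m$ fixes $\ran v_n\oplus G_1\oplus\dots\oplus G_n$, which gives $P_mP_n=P_n$. For $z=(x,(g_k))$, the vector $P_nz$ depends only on $u_nx$ and $g_1,\dots,g_n$. The operator $P_m$ changes none of these, because
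\[
u_nv_m\rho_mz=u_n(2I-T_m)T_mx+u_n(I-T_m)v_mg_m=u_nx.
\]
Thus $P_nP_m=P_n$.

Put $y_n=(2I-T_n)x$, so that $y_n\to x$. We have
\[
Q_nz=(T_ny_n,\,u_n(I-T_n)y_n)+j_n(I-t_n)g_n\longrightarrow(x,0).
\]
Therefore $(P_n)$ defines an FDD of $X\oplus W$. Denote its blocks by $B_n$.

The block $B_1$ is isomorphic to $G_1$. For $n\geqslant2$ we have
\[
Q_n+e_{n-1}=(P_n-P_{n-1})+Q_{n-1},
\]
and each side is a sum of two uniformly bounded projections which annihilate each other. Hence $B_n\oplus G_{n-1}$ is uniformly isomorphic to $G_n\oplus G_{n-1}$. Using the second copy of $W$, we see that $B_1$ and the spaces $B_n\oplus G_{n-1}$ are the blocks of an FDD of $X\oplus W\oplus W$. These blocks have bases with uniformly bounded constants.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:qwep}(2)]
Let $M$ be a QWEP von Neumann algebra such that $M_*$ is separable and has the BAP. If $M$ is a finite direct sum of matrix algebras over abelian algebras, then $M_*$ is isomorphic to a separable $L_1(\mu)$ and has a basis.

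Otherwise $M$ has a nonzero properly infinite summand, a nonzero summand of type $\mathrm{II}_1$, or nonzero summands of type $\mathrm I_d$ for arbitrarily large $d$. In each case $M$ contains mutually orthogonal systems of matrix units $(e^k_{ab})_{a,b\leqslant n_k}$, where $(n_k)$ lists every positive integer infinitely often. They define a normal $*$-homomorphism $(\sum M_{n_k})_{\ell_\infty}\to M$. Choose normal states $\omega_k$ with $\omega_k(e_{11}^k)=1$. The contractions $x\mapsto(\omega_k(e^k_{1a}xe^k_{b1}))_{a,b}$ together form a normal left inverse of this homomorphism. So $(\sum S_1^{n_k})_{\ell_1}$ is isomorphic to a complemented subspace of $M_*$. It follows that $M_*$ is isomorphic to $M_*\oplus(\sum S_1^{N_n})_{\ell_1}$ for every sequence $(N_n)$.

Let $(R_n)$ be the sequence given by Theorem \ref{T:commute}, which is uniformly bounded. Proposition \ref{P:factor} gives uniformly bounded operators $u_n=a_nR_n:M_*\to S_1^{N_n}$ and $v_n:S_1^{N_n}\to\ran R_n$ with $v_nu_n=R_n^2$. For $m>n$ we have $R_m^2v_n=v_n$ and $u_nR_m^2=u_n$. By Proposition \ref{P:l1} and Lemma \ref{L:units}, the space $M_*\oplus W\oplus W$ has a basis, where $W=(\sum S_1^{N_n})_{\ell_1}$. This space is isomorphic to $M_*$.
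\end{proof}

It remains to prove Theorem \ref{T:commute}. Let $\beta$ be a constant for the BAP of $M_*$. Given a finite dimensional $E\subseteq M_*$, call an operator $R$ on $M$ {\em $E$-admissible} if it is normal, has finite rank, and satisfies $Rx-x\in E^\perp$ for all $x\in M$. The last condition says that the preadjoint $R_*$ fixes $E$. We first show that the constant $\beta$ can be made almost invisible on a given finite dimensional subspace of $M$.

\begin{lemma}\label{L:cut}
For finite dimensional $E\subseteq M_*$ and $F\subseteq M$, and for $\eta>0$, there is an $E$-admissible $R$ with $\|R\|\leqslant\beta+\eta$ and $\|R|_F\|\leqslant1+\eta$.
\end{lemma}

\begin{proof}
The normal finite rank operators of norm at most $\beta$ form a convex set whose point-weak$^*$ closure contains the identity. By convexity, this set contains a net $(R_\alpha)$ such that $R_\alpha x\to x$ $\sigma$-strongly for all $x\in M$.

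Let $x_1,\dots,x_d$ be an Auerbach basis of $F$, and let $\delta>0$ satisfy $d\delta\leqslant\eta/2$. Put $h_\alpha=\sum_i|R_\alpha x_i-x_i|^2$, and let $p_\alpha$ be the spectral projection of $h_\alpha$ for $[0,\delta^2]$. Since $1-p_\alpha\leqslant\delta^{-2}h_\alpha$, we have $p_\alpha\to1$ $\sigma$-strongly. Define $R'_\alpha x=(R_\alpha x)p_\alpha$. Then $\|R'_\alpha\|\leqslant\beta$ and $\|R'_\alpha x_i-x_ip_\alpha\|\leqslant\delta$, so $\|R'_\alpha|_F\|\leqslant1+\eta/2$.

We still have $R'_\alpha x\to x$ $\sigma$-strongly, so the preadjoints converge to the identity in the weak operator topology. Fix a projection $P$ of $M_*$ onto $E$. By Mazur's theorem, some convex combination $R'$ of the $R'_\alpha$ satisfies $\|(I-R'_*)P\|\leqslant\eta/2$. Define $R$ by $R_*=R'_*+(I-R'_*)P$.
\end{proof}

We cannot ask that $R$ fix $F$, as $M$ may fail the approximation property. Instead we move $F$ slightly. The averaging argument is related to the proof by Casazza and Kalton \cite{CK} that the metric approximation property of a separable space can be realized by commuting operators.

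\begin{lemma}\label{L:move}
For finite dimensional $E\subseteq M_*$ and $F\subseteq M$, and for $0<\eta\leqslant1$, there are an $E$-admissible $S$ and a linear map $\theta:F\to M$ such that
\[
\|S\|\leqslant\beta+1,\quad\|\theta\|\leqslant1+\eta,\quad S\theta=\theta,\quad\textrm{and}\quad\theta x-x\in E^\perp\ \textrm{ for all }x\in F.
\]
\end{lemma}

\begin{proof}
Let $P$ be a normal projection of $M$ onto $F$. By enlarging $E$, we may assume that $P$ vanishes on $E^\perp$. Fix a positive integer $k\geqslant6\|P\|$, and then choose $0<\delta\leqslant\frac12$ and $L$ so that
\[
(1+\delta)^k+k^2(\beta+1)^k/L\leqslant1+\eta.
\]
Using Lemma \ref{L:cut}, choose $R_1,\dots,R_L$ in turn, each of norm at most $\beta+\delta$. We require that $R_l$ be admissible for $E+\sum_{i<l}\ran(R_i)_*$ and have norm at most $1+\delta$ on $F+\sum_{i<l}\ran R_i$. The first requirement gives $R_iR_l=R_i$ for $i<l$.

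Consider a product of $m\leqslant k$ of these operators with distinct indices. We may delete any factor whose left neighbor has a smaller index, until the indices decrease from left to right. By the second requirement, the product then has norm at most $(1+\delta)^k$ on $F$.

Now let $R=\frac1L\sum_lR_l$. The operator $R^m$ is the average of $L^m$ products, and the proportion of them having a repeated index is at most $k^2/L$. Hence
\[
\|R^m|_F\|\leqslant1+\eta\hspace{1cm}\textrm{for all }0\leqslant m\leqslant k.
\]
Put $\theta=\frac1k\sum_{m=0}^{k-1}R^m|_F$. As $R$ is $E$-admissible, $\theta x-x\in E^\perp$ for $x\in F$, and so $P\theta$ is the identity of $F$. The map $\theta-R\theta=\frac1k(I-R^k)|_F$ takes values in $E^\perp$ and has norm at most $3/k$. Thus $S=R+(\theta-R\theta)P$ has all the required properties.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:commute}]
Let $(\omega_n)$ be dense in $M_*$. We construct increasing finite dimensional spaces $E_n\subseteq M_*$ and normal finite rank operators $S_{1,n},\dots,S_{n,n}$ on $M$ such that
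\begin{equation}\label{E:relation}
S_{j,n}S_{i,n}=S_{i,n}\hspace{1cm}\textrm{for all }i<j\leqslant n.
\end{equation}
Let $E_0=0$. At step $n$, put
\[
E_n=E_{n-1}+\C\omega_n+\sum_{i<n}\ran(S_{i,n-1})_*\qquad\textrm{and}\qquad F=\sum_{i<n}\ran S_{i,n-1}.
\]
Apply Lemma \ref{L:move} to $E_n$ and $F$ with $\eta=2^{-n}$. Set $S_{n,n}=S$, and set $S_{i,n}=\theta S_{i,n-1}$ for $i<n$. For $j<n$ the operator $S_{j,n-1}$ vanishes on $E_n^\perp$, so $S_{j,n-1}\theta=S_{j,n-1}|_F$. Together with $S\theta=\theta$, this proves \eqref{E:relation}.

Fix $i$. The operators $(S_{i,n})_*$ for $n\geqslant i$ have norm at most $3(\beta+1)$. Their ranges decrease with $n$, and so lie in $E_{i+1}$. For $n>i$, the operators $(S_{i,n})_*$ and $(S_{i,n-1})_*$ agree on $E_n$. Hence $(S_{i,n})_*$ converges pointwise to an operator $T_i$ of norm at most $3(\beta+1)$, which fixes $E_i$ and has range in $E_{i+1}$.

It follows that $T_i$ converges pointwise to the identity and that $T_jT_i=T_i$ for $i<j$. Taking preadjoints in \eqref{E:relation} and letting $n\to\infty$ gives $T_iT_j=T_i$.
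\end{proof}

\begin{remark}
We obtain no uniform complete bounds for the partial sums, because the factorizations in Proposition \ref{P:factor} and Lemma \ref{L:model} control only the ordinary norms. Thus we do not decide whether $C_r^*(\F_n)$ has a completely bounded basis. For general operator spaces, Guillot and Cutrona \cite{GC} have shown that a completely bounded frame does not guarantee such a basis. We also do not know whether the QWEP hypothesis can be removed from Theorem \ref{T:qwep}.
\end{remark}

\end{document}
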